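\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Extreme eigenvalues]{Large Deviations for Random Matrices at all Scales from $\sqrt n$ to $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a joint large deviation principle for the extreme eigenvalues, at both ends of the spectrum, of a symmetric $n\times n$ matrix with independent identically distributed sub-Gaussian entries, at every scale from $\sqrt n$ to $n$. Above $\sqrt n$ nothing more is required of the tails, and the rate function is obtained from Hilbert-Schmidt kernels. At the scale $\sqrt n$ of the bulk we require only that $t^{-2}\log \bbP[\pm x_{1,1}>t]$ have limits, finite or not, and the rate function is obtained from block Jacobi operators. We show that neither condition on the tails can be omitted.
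\end{abstract}

\maketitle

\section{Introduction}

Let $X=\{x_{i,j}\}$ be a real symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, with a nondegenerate law $\mu$. Put
$$
\Lambda(\theta)=\log\int e^{\theta x}\mu(dx),\qquad h(x)=\sup_\theta[\theta x-\Lambda(\theta)].
$$
Chatterjee and Varadhan \cite{CV} proved a large deviation principle with speed $n^2$ for the spectrum of $X/n$, assuming that $\int e^{\theta x^2}d\mu<\infty$ for \emph{every} $\theta$. We study $X/a_n$ for $\sqrt n\le a_n\le n$, assuming that $\mu$ is sub-Gaussian:
\begin{equation}\label{subg}
\int e^{\theta x^2}\mu(dx)<\infty\quad\text{for some }\theta>0 .
\end{equation}

For $\sqrt n\ll a_n\ll n$, Neeman, Radin and Sadun \cite{NRS} treated the largest singular values, and also the largest eigenvalues when the infimum of $h(x)/x^2$ is reached on the positive half line. The hardest scale is $\sqrt n$, where the extreme eigenvalues interact with the bulk. If $\mu$ has mean $0$ and variance $1$ and $\Lambda(\theta)\le\theta^2/2$, Guionnet and Husson \cite{GH1,GH2} showed that they deviate as in the Gaussian case; see also \cite{HK}. Without this inequality the rate depends on $\mu$ \cite{AGH}. The strongest result in that case is due to Cook, Ducatez and Guionnet \cite{CDG}. It is a large deviation principle for the largest eigenvalue alone. It assumes that $\Lambda''$ is bounded, a condition on the limits of $\Lambda(\theta)/\theta^2$ at $\pm\infty$, and that the supremum of this ratio is its supremum over $\theta>0$. We obtain the joint law of all the extreme eigenvalues under a weaker hypothesis, which holds for all the tails allowed in \cite{CV}.

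For a bounded self adjoint operator $A$ let
$$
\lambda_j^\pm(A)=\max\Big\{0,\ \sup_{\dim V=j}\ \min_{v\in V,\,|v|=1}\pm\langle v,Av\rangle\Big\},\qquad S(A)=(\lambda_j^\pm(A))_{j\ge1}.
$$
Then $S(A)$ belongs to the space $\cS$ of pairs $S=(s_j^\pm)$ of nonincreasing nonnegative sequences. We give $\cS$ the product topology, which on square summable sequences is the topology of \cite{CV}. It is generated by
$$
|S-\tilde S|_r=\max_{j\le r,\,\pm}|s_j^\pm-\tilde s_j^{\pm}|,\qquad r\ge 1,
$$
and $|S(A)-S(B)|_r\le\|A-B\|$. We say that $S_n=S(X/a_n)$ satisfies the large deviation principle with rate function $J$ if the sets $\{J\le c\}$ are compact and, for closed $C$ and open $U$,
$$
\limsup_{n\to\infty}\frac1{a_n^2}\log\bbP[S_n\in C]\le-\inf_CJ,\qquad
\liminf_{n\to\infty}\frac1{a_n^2}\log\bbP[S_n\in U]\ge-\inf_UJ.
$$
Each of our rate functions comes from a family of objects $\omega$, having a spectrum $S(\omega)$ and a cost $I(\omega)$, by contraction and lower semicontinuous regularization:
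\begin{equation}\label{J}
J(S)=\sup_{r\ge1,\ \eps>0}\ \inf\{I(\omega):|S(\omega)-S|_r\le\eps\}.
\end{equation}

\begin{theorem}\label{above}
Assume \eqref{subg}. Let either $a_n=n$ and $D=[0,1]^2$, or $\sqrt n\ll a_n\ll n$, $D=[0,\infty)^2$ and $\int x\,d\mu=0$. Then $S(X/a_n)$ satisfies the large deviation principle with the rate function \eqref{J}, where the objects are the symmetric kernels $k\in L^2(D)$, viewed as integral operators, and
$$
I(k)=\frac12\int_Dh(k(x,y))\,dxdy .
$$
\end{theorem}

At the scale $\sqrt n$ we take $\mu$ with mean $0$ and variance $1$, and assume that the limits
\begin{equation}\label{tails}
c_\pm=-\lim_{t\to\infty}t^{-2}\log\mu\{x:\pm x>t\}\in(0,\infty]
\end{equation}
exist. The hypothesis of \cite{CV} is the case $c_+=c_-=\infty$. By the G\"artner-Ellis theorem, \eqref{tails} holds whenever $\Lambda(\theta)/\theta^2$ has finite limits at $\pm\infty$. Put $q(x)=c_\pm x^2$ for $\pm x>0$, and $q(0)=0$. Let $h_p$ be the Cram\'er function of the $p\times p$ matrix $\xi\xi^T$, where $\xi$ has law $\mu^{\otimes p}$:
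$$
h_p(\Gamma)=\sup_{Q=Q^T}\big[\tr Q\Gamma-\log\bbE e^{\langle\xi,Q\xi\rangle}\big].
$$
A \emph{Jacobi operator of width $d$} is a semi-infinite symmetric block tridiagonal matrix $H$ with $d\times d$ diagonal blocks $D_1,D_2,\dots$ and off-diagonal blocks $\Gamma_1^{1/2},\Gamma_2^{1/2},\dots$, where the $\Gamma_l$ are positive definite and $(D_l,\Gamma_l)=(0,\Id)$ for large $l$. Its cost is
\begin{equation}\label{I0}
I_0(H)=\sum_l\Big[\frac14\tr D_l^2+\frac12(\tr\Gamma_l-d-\log\det\Gamma_l)\Big].
\end{equation}
A \emph{configuration} $\omega$ consists of integers $p,m\ge0$, a number $\tau>0$, a symmetric matrix $Z=\{z_{i,j}\}$ of size $p+m$, a positive semidefinite matrix $\Gamma$ of size $p$, and a Jacobi operator $H$ of width at least $m+p$ whose upper left $m\times m$ corner is zero. With blocks of sizes $p,m,p$ let
$$
A(Z,\Gamma)=\begin{pmatrix}Z_{00}&Z_{01}&\Gamma^{1/2}\\ Z_{10}&Z_{11}&0\\ \Gamma^{1/2}&0&0\end{pmatrix}.
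$$
We extend this matrix by zeros, let $H$ act on the coordinates $p+1,p+2,\dots$, and define
\begin{gather*}
S(\omega)=S(A(Z,\Gamma)+H),\\
I(\omega)=\frac{\tau^2}2\sum_{i,j>p}h\Big(\frac{z_{i,j}}\tau\Big)+\sum_{i\le p,\ j\ge i}q(z_{i,j})+h_p(\Gamma)+I_0(H).
\end{gather*}
The first term is $I(k)$ for a step kernel, and pays for a submatrix of size of order $\sqrt n$. The next two pay for $p$ exceptional rows, which we call \emph{hubs}. The last pays for a deviation spread over the whole matrix, and does not depend on $\mu$. Our main theorem says that there are no other mechanisms.

\begin{theorem}\label{main}
Let $\mu$ have mean $0$ and variance $1$ and satisfy \eqref{tails}. Then $S(X/\sqrt n)$ satisfies the large deviation principle, at speed $n$, with the rate function \eqref{J}, where the objects are the configurations.
\end{theorem}

By contraction, any finite number of the largest and smallest eigenvalues satisfy a joint large deviation principle. This covers every centered bounded law. It includes the centered Bernoulli laws with parameter above $\frac12$, for which the last assumption of \cite{CDG} fails. The third theorem concerns our hypotheses.

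\begin{theorem}\label{sharp}
{\rm(a)} If \eqref{subg} fails, then at none of the above scales does $S(X/a_n)$ satisfy a large deviation principle with speed $a_n^2$ and compact level sets.

{\rm(b)} There is a symmetric sub-Gaussian law of variance $1$ for which the largest eigenvalue of $X/\sqrt n$ satisfies no large deviation principle with speed $n$.
\end{theorem}

For Theorem \ref{above} we cover the event by convex sets centered at matrices of low rank, an idea taken from Cook and Dembo \cite{CD}; see also \cite{Au,NRS}. For Theorem \ref{main} we condition on the large coordinates of the eigenvectors and separate scales by pigeonholing, as is done in \cite{CDG}, but we do not use spherical integrals. We freeze the entries selected by an energy increment argument in the manner of Frieze and Kannan \cite{FK}, and show that the others can be made Gaussian. Lindeberg's method with a smoothed maximum, as in \cite{Ch}, does this for eigenvalues computed with delocalized test vectors. The main step, Lemma \ref{cutoff}, removes that restriction by resampling rows. The Gaussian matrix is then put in block tridiagonal form. The cost \eqref{I0} is the matrix form of the Killip-Simon functional \cite{KS}, whose role as a rate function was found by Gamboa, Nagel and Rouault \cite{GNR}. Han \cite{Han} has recently used Gaussian comparison and Krylov spaces for the spectral radius of non-Hermitian matrices.

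\section{Some basic lemmas}

We write $|v|$ for the Euclidean norm and $\|M\|$ for the operator norm. $P_B$ is the projection on a subspace or set of coordinates $B$. $M_{BC}$ is a submatrix, extended by zeros when convenient, and $U_i$ is the $i$th row of $U$. Estimates are asserted for large $n$.

A subset of the unit ball of a $d$-dimensional normed space has a $\zeta$-net of at most $(1+2/\zeta)^d$ points. Writing them as $RUV^T$ with $\|U\|,\|V\|\le1$, we see that the symmetric $N\times N$ matrices of rank at most $\nu$ and norm at most $R$ have, for $\eps\le R$, an $\eps$-net of size at most
\begin{equation}\label{net}
(CR/\eps)^{2N\nu}.
\end{equation}
Let $\|M\|_{(\nu)}^2$ be the sum of the squares of the $\nu$ largest singular values of $M$.

\begin{lemma}\label{norm}
Let $M$ be symmetric of size $N$, with independent entries on and above the diagonal satisfying $\bbE e^{\theta M_{i,j}}\le e^{C\theta^2}$ for all $\theta$. Then $\bbP[\|M\|_{(\nu)}\ge t]\le e^{5N\nu-ct^2}$, where $c>0$ depends only on $C$.
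\end{lemma}

\begin{proof}
$\|M\|_{(\nu)}$ is the maximum of $\tr U^TMV$ over $N\times\nu$ matrices with $\|U\|\le1$ and $\|V\|_{HS}\le1$. It is at most twice the maximum over two $\frac14$-nets, each of size at most $9^{N\nu}$. Since $\|UV^T\|_{HS}\le1$, each of these linear forms exceeds $t/2$ with probability at most $e^{-ct^2}$.
\end{proof}

The sets $\{s_1^\pm\le R\}$ are compact, so $S_n$ is exponentially tight in Theorems \ref{above} and \ref{main}. By \cite[Lemma 1.2.18]{DZ} it is therefore enough to prove, for all $\omega,r,\eps$ and $S$,
\begin{align}
\liminf_{n\to\infty}a_n^{-2}\log\bbP[|S_n-S(\omega)|_r\le\eps]&\ge-I(\omega),\label{L}\\
\inf_{r,\eps}\limsup_{n\to\infty}a_n^{-2}\log\bbP[|S_n-S|_r\le\eps]&\le-J(S).\label{U}
\end{align}

\begin{lemma}\label{convex}
Let $\xi_i$ be finitely many independent integrable random vectors with Cram\'er functions $g_i$. Let $C$ be a closed convex set with $\bbP[\xi\in C]>0$, and $\bar\xi=\bbE[\xi\mid\xi\in C]$. Then $\bar\xi\in C$ and $\bbP[\xi\in C]\le\exp[-\sum_ig_i(\bar\xi_i)]$.
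\end{lemma}

\begin{proof}
By Jensen's inequality $\bbE e^{\langle\theta,\xi\rangle}\ge\bbP[\xi\in C]e^{\langle\theta,\bar\xi\rangle}$. Optimize over $\theta$.
\end{proof}

\begin{lemma}\label{tilt}
Let $\{y_{a,b}\}$ be symmetric of size $m$, with $h(y_{a,b})<\infty$. Let $X$ have size $N$, divide the indices into $m$ groups of sizes $N/m+O(1)$, and let $\bar X$ equal $y_{a,b}$ on the block $(a,b)$. Then
$$
\bbP[\|X-\bar X\|\le N^{3/4}]\ge\exp\Big[-\frac{N^2}{2m^2}\sum_{a,b}h(y_{a,b})-o(N^2)\Big].
$$
\end{lemma}

\begin{proof}
If $h(y)<\infty$, there is a sub-Gaussian law with mean $y$ and entropy $h(y)$ relative to $\mu$. It is an exponential tilt of $\mu$, or the point mass at an end of the support. Give the entries these laws, and call their joint law $Q$. By Lemma \ref{norm} the event $\cA$ in question has $Q(\cA)\to1$. Now use the entropy inequality $\log\bbP(\cA)\ge-(\mathrm{Ent}(Q|\bbP)+\log2)/Q(\cA)$.
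\end{proof}

Whenever we work at the scale $\sqrt n$, $\mu$ is sub-Gaussian with mean $0$ and variance $1$, and $W=X/\sqrt n$. We denote by $G$ a GOE matrix, with variances $1/n$ off the diagonal and $2/n$ on it, and by $\sigma$ the semicircle law on $[-2,2]$.

\begin{lemma}\label{semi}
If $f$ is a difference of convex Lipschitz functions and $\eps>0$, then $\bbP[|\frac1n\tr f(W)-\int fd\sigma|>\eps]\le e^{-cn^2}$ for some $c>0$. The same holds for $G$.
\end{lemma}

\begin{proof}
For bounded entries, Guionnet and Zeitouni \cite[Theorem 1.1]{GZ} give this bound with the expectation in place of $\int fd\sigma$. Given $\delta>0$, Cram\'er's theorem shows that for large $L$ we have $\sum x_{i,j}^2{\bf 1}_{|x_{i,j}|>L}\le\delta^2n^2$ outside an event of probability $e^{-cn^2}$. By the Hoffman-Wielandt inequality, truncation at $L$ then changes $\frac1n\tr f(W)$ by at most $\delta\,\mathrm{Lip}(f)$. Wigner's theorem identifies the center of concentration up to $O(\delta)$.
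\end{proof}

By interlacing we get the following consequence. For all $r,\eps$ there is $\delta>0$ such that, outside an event of probability $e^{-cn^2}$,
\begin{equation}\label{edge}
\lambda_r^\pm(M)\ge2-\eps
\end{equation}
for every symmetric $M$ that agrees with $W$ (respectively $G$) outside $\delta n$ rows and columns. The last lemma is the IMS localization formula.

\begin{lemma}\label{glue}
Let $M$ be bounded, self adjoint and block tridiagonal with respect to finite dimensional levels $1,2,\dots$. Let $M_{\le b}$ and $M_{\ge a}$ be its compressions to the indicated levels. For $a<b$,
$$
\lambda_j^\pm(M_{\le b})\le\lambda_j^\pm(M)\le\max\{\lambda_j^\pm(M_{\le b}),\|M_{\ge a}\|\}+\frac{3\|M\|}{(b-a)^2}.
$$
\end{lemma}

\begin{proof}
The first inequality is clear. Let $\phi_l$ be $0$ for $l\le a$, $\pi/2$ for $l\ge b$, and linear in between. Let $\chi_1,\chi_2$ multiply level $l$ by $\cos\phi_l,\sin\phi_l$. The blocks of $M-\chi_1M\chi_1-\chi_2M\chi_2$ are $(1-\cos(\phi_l-\phi_{l'}))M_{l,l'}$, so its norm is at most $3\|M\|/(b-a)^2$. Every $j$-dimensional space contains a unit vector $u$ with $\chi_1u$ orthogonal to the top $j-1$ eigenvectors of $\pm M_{\le b}$. Since $|\chi_1u|^2+|\chi_2u|^2=1$, the second inequality follows.
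\end{proof}

\section{Comparison}

A \emph{background} consists of sets $T_0\subset T\subset\{1,\dots,n\}$, weights $w_i\in[n^{-1/2},\infty]$ that are infinite exactly on $T_0$, and a deterministic symmetric matrix $Y$. The pair $(i,j)$ is \emph{frozen} if both indices are in $T$ or one is in $T_0$. We write $M^\circ$ for $M$ with the frozen entries replaced by $0$, and put $w(B)=\sum_{i\in B}w_i^2$ and $\alpha_{i,j}=\sqrt n\,w_iw_j$. The background is \emph{$(\rho,R)$-admissible} if
\begin{enumerate}
\item[(A1)] $|T|\le\rho n$, $Y^\circ=0$ and $\|Y\|\le R$;
\item[(A2)] $\|YP_B\|\le\rho$ whenever $w(B)\le1$;
\item[(A3)] over the pairs that are not frozen, $\max\alpha_{i,j}\le\rho$ and $\sum\alpha_{i,j}^3\le\rho n$.
\end{enumerate}
For $1\le K\le\infty$ define the restricted eigenvalues
$$
\lambda_j^{(K)}(M)=\max_U\min_{|a|=1}\langle Ua,MUa\rangle,
$$
where $U$ runs over the $n\times j$ matrices with $\|U\|\le1$ and $|U_i|\le Kw_i$ for all $i$. They increase with $K$, and $\lambda_j^{(\infty)}=\lambda_j^+$. Suppose the columns of $U$ are orthonormal eigenvectors for the $r$ largest eigenvalues of $M$, and $B\supset\{i:|U_i|>Kw_i\}$. Testing with the columns of $U-P_BU$ gives
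\begin{equation}\label{trunc}
\lambda_j^{(K)}(M)\ge\lambda_j^+(M)-2\|M\|\,\|P_BU\|,\qquad j\le r.
\end{equation}
Given $S\in\cS$ and $r$, let
$$
\Delta_K(M)=\max_{j\le r,\,\pm}\max\big\{s_j^\pm-\lambda_j^{(1)}(\pm M),\ \lambda_j^{(K)}(\pm M)-s_j^\pm\big\}.
$$
This increases with $K$, is $1$-Lipschitz in the operator norm, and satisfies $|S(M)-S|_r\le\Delta_\infty(M)$.

In the three statements of this section $r$, $R$, $\Theta$ and $\eps\in(0,1)$ are given. The bounds hold for $n\ge n_0$, uniformly over $S$, $t\ge0$ and $(\rho,R)$-admissible backgrounds. They also hold with $W$ and $G$ exchanged.

\begin{theorem}\label{compare}
There is $\rho>0$ such that
$$
\bbP[\Delta_\infty(Y+W^\circ)\le t]\le e^{\eps n}\,\bbP[\Delta_\infty(Y+G^\circ)\le t+3\eps]+e^{-\Theta n}.
$$
\end{theorem}

Since $\Delta_K\le\Delta_\infty$, this follows from the next two lemmas, applied with $\eps/2$ and $\Theta+2$. In both proofs we fix, by Lemma \ref{norm}, an $R'$ such that $W$ and $G$, with any given symmetric set of entries replaced by $0$, have norm at most $R'$ outside an event of probability $e^{-(\Theta+2)n}$.

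\begin{lemma}\label{lind}
For every $K<\infty$ there is $\rho>0$ such that
$$
\bbP[\Delta_K(Y+W^\circ)\le t]\le e^{\eps n}\,\bbP[\Delta_K(Y+G^\circ)\le t+\eps]+e^{-\Theta n}.
$$
\end{lemma}

\begin{proof}
In the definition of $\Delta_K$ restrict $U$ and $a$ to $\zeta$-nets, of size at most $(3/\zeta)^{rn}$. This changes $\Delta_K(M)$ by at most $4\zeta\|M\|$. Next replace each maximum and minimum by $\pm(\beta n)^{-1}\log\sum\exp(\pm\beta n\,\cdot)$, which changes it by at most $C(r,\zeta)/\beta$. With $\zeta$ small and then $\beta$ large, we obtain a smooth $F$ such that $|F-\Delta_K|\le\eps/4$ when $\|M\|\le R+R'$. Put
$$
g(M)=\big(1+\exp[\beta'n(F(M)-t-\eps/2)]\big)^{-1},\qquad\beta'=4(\Theta+2)/\eps .
$$
Then
\begin{align*}
\bbP[\Delta_K(Y+W^\circ)\le t]&\le2\,\bbE g(Y+W^\circ)+e^{-(\Theta+2)n},\\
\bbE g(Y+G^\circ)&\le\bbP[\Delta_K(Y+G^\circ)\le t+\eps]+2e^{-(\Theta+2)n}.
\end{align*}

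Consider $g$ as a function of one entry $x=\sqrt nM_{i,j}$ that is not frozen, and write $\alpha=\alpha_{i,j}\le1$. Each $n\langle Ua,MUa\rangle$ is affine in $x$, with slope at most $2K^2\alpha$ in absolute value. Bounds of the form $|\phi^{(l)}|\le C\alpha^l$, $l=1,2,3$, pass from a family of functions $\phi$ to $\log\sum e^{\phi}$, with a new constant that does not depend on the size of the family. Hence they hold for $\log g$, with $C$ independent of $n$, $\rho$, $S$, $t$, the background and the other entries. It follows that
$$
|g^{(l)}(x)|\le C\alpha^le^{C|x|}g(0),\qquad g(x)\ge e^{-C|x|}g(0).
$$
By Taylor's formula, replacing $x$ by a Gaussian variable with the same first two moments changes the average of $g$ over $x$ by a factor of at most $1+C\alpha^3$, in either direction. On the diagonal, where only the means agree, the factor is at most $1+C\alpha^2$. We replace the entries one at a time. By (A3) the ratio of $\bbE g(Y+W^\circ)$ to $\bbE g(Y+G^\circ)$ lies between $e^{-C\rho n}$ and $e^{C\rho n}$, and it remains to take $\rho$ small.
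\end{proof}

A restricted eigenvalue can miss an eigenvector with large coordinates. The next lemma shows that little probability is gained by hiding an eigenvalue in this way.

\begin{lemma}\label{cutoff}
There are $K<\infty$ and $\rho>0$ such that
$$
\bbP[\Delta_K(Y+W^\circ)\le t]\le2\,\bbP[\Delta_\infty(Y+W^\circ)\le t+2\eps]+5e^{-\Theta n}.
$$
\end{lemma}

\begin{proof}
Write $\Xi$ for $W^\circ$ or $G^\circ$, $M=Y+\Xi$, and $\Delta_K=\Delta_K(M)$. Fix $\kappa\in(0,1)$ with $6(R+R')\sqrt r\,\kappa^{1/4}\le\eps$, and let
$$
f(x)=\frac1{\max(2-x,\kappa)},\qquad\text{so that}\quad\int fd\sigma\le\int\frac{\sigma(dx)}{2-x}=1.
$$
We will choose $\theta\in(0,\kappa)$ small and take $\rho=\theta$. Let $\Omega$ be the event that $\|\Xi\|\le R'$, that $\lambda_r^\pm(M)\ge2-\kappa/10$, and that
\begin{equation}\label{trace}
\tr f(\pm M_{B^cB^c})\le1.01\,n\quad\text{for both signs}
\end{equation}
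whenever $|B|\le\theta n$. As $f$ is monotone, deleting a row and column changes such a trace by at most $1/\kappa$. Thus Lemma \ref{semi} and \eqref{edge} give $\bbP(\Omega^c)\le2e^{-\Theta n}$ for small $\theta$.

\smallskip
\emph{Step 1: bad sets.} Call a set $B$ with $|B|\le\theta n$ \emph{bad} if \eqref{trace} holds and
$$
\|\Xi_{BB}\|>\tfrac14\quad\text{or}\quad\max_\pm\|f(\pm M_{B^cB^c})^{1/2}\,\Xi_{B^cB}\|^2>\tfrac98 .
$$
The Hanson-Wright inequality \cite{RV} states that a vector $\xi$ with independent, centered, uniformly sub-Gaussian coordinates satisfies
$$
\bbP\big[|\langle\xi,Q\xi\rangle-\bbE\langle\xi,Q\xi\rangle|>s\big]\le2\exp\big[-c'\min(s^2/\|Q\|_{HS}^2,\ s/\|Q\|)\big].
$$
Condition on $\Xi_{B^cB^c}$, and take $Q=f(\pm M_{B^cB^c})$ and $\xi=\sqrt n\,\Xi_{B^cB}z$ with $|z|=1$. The coordinates of $\xi$ have variance at most $1$. So under \eqref{trace}, $|Q^{1/2}\Xi_{B^cB}z|^2>1.02$ has probability at most $2e^{-c''\kappa^2n}$. Use a $\frac1{100}$-net of vectors $z$, and Lemma \ref{norm} for $\Xi_{BB}$. We obtain $c>0$, not depending on $\theta$, such that for all small $\theta$
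\begin{equation}\label{bad}
\bbP[B\text{ is bad}\mid\Xi_{B^cB^c}]\le e^{-3cn}.
\end{equation}
We also take $\theta$ so small that there are at most $e^{cn}$ sets with $|B|\le\theta n$, and that $\eta=6R'\sqrt\theta$ satisfies $\lceil\Theta/c\rceil\eta\le\eps$.

\smallskip
\emph{Step 2: resampling.} Let $1\le K<\infty$. Call $B$ \emph{light} if $w(B)\le\theta/K^2$; this implies $|B|\le\theta n$. For light $B$, every test matrix in $\Delta_K$ has $\|P_BU\|\le\sqrt\theta$, and so
$$
|\Delta_K-\Delta_K(Y+\Xi_{B^cB^c})|\le2\sqrt\theta\,\|\Xi\|.
$$
Hence $\Omega\cap\{\Delta_K\le t\}$ is contained in
$$
\cA_B=\{\Delta_K(Y+\Xi_{B^cB^c})\le t+2R'\sqrt\theta,\ \|\Xi_{B^cB^c}\|\le R'\},
$$
an event determined by $\Xi_{B^cB^c}$. The independent matrix $\Xi-\Xi_{B^cB^c}$ has norm at most $R'$ with probability at least $\frac12$, so that $\bbP(\cA_B)\le2\bbP[\Delta_K\le t+\eta]$. Using \eqref{bad} and summing over $B$,
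\begin{equation}\label{resample}
\bbP[\Omega,\ \Delta_K\le t,\ \text{some light set is bad}]\le e^{-cn}\,\bbP[\Delta_K\le t+\eta].
\end{equation}

\smallskip
\emph{Step 3: delocalization.} Suppose that $\Omega$ holds and no light set is bad. Put $K'=K\sqrt{r/\theta}$. Let $U$ consist of the top $r$ eigenvectors of $M$. The set $B=\{i:|U_i|>K'w_i\}$ is light. Let $u$ be a column of $U$, with eigenvalue $\lambda\ge2-\kappa/10$, and write $z=P_Bu$, $y=P_{B^c}u$, $M'=M_{B^cB^c}$, $N=\Xi_{B^cB}$. The eigenvalue equation and (A2) give
$$
(\lambda-M')y=Nz+e\ \text{ with }|e|\le\kappa,\qquad\lambda|z|^2\le\kappa+\tfrac14|z|^2+\langle Nz,y\rangle .
$$
Let $\Pi$ be the spectral projection of $M'$ on $(2-\kappa,\infty)$. Let $Q$ be $0$ on the range of $\Pi$ and $(\lambda-M')^{-1}$ on its complement. Then $\Pi\le\kappa f(M')$, $0\le Q\le\frac{10}9f(M')$, and $y=\Pi y+QNz+Qe$. Since $B$ is not bad,
$$
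\langle Nz,y\rangle\le\sqrt{9\kappa/8}+\tfrac54|z|^2+\sqrt{5/4}\,\sqrt{10\kappa/9}\le\tfrac54|z|^2+2.25\sqrt\kappa .
$$
As $\lambda\ge1.9$, we conclude that $|z|^2\le9\sqrt\kappa$. Thus $\|P_BU\|\le3\sqrt r\,\kappa^{1/4}$. The same argument applies to $-M$, and \eqref{trunc} gives $\Delta_\infty\le\Delta_{K'}+\eps$.

\smallskip
\emph{Step 4: iteration.} Since $\Delta_K\le\Delta_{K'}$, Step 3 and \eqref{resample} show that
$$
\bbP[\Delta_{K'}\le t]\le\bbP[\Delta_\infty\le t+\eps]+2e^{-\Theta n}+e^{-cn}\,\bbP[\Delta_K\le t+\eta].
$$
Apply this $i_0=\lceil\Theta/c\rceil$ times, starting from $K'=(r/\theta)^{i_0/2}$, and bound the last probability by $1$. The shifts of $t$ add up to at most $\eps$, and summing the geometric series proves the lemma.
\end{proof}

\section{Gaussian matrices}

Fix $p\ge0$, $d\geq 1$ and $0\le m\le d$. Let $G'$ be $G$ with its first $p$ rows and columns replaced by $0$, and let $A$ be a symmetric matrix supported on the first $p+d$ coordinates. Jacobi operators act on the coordinates after the $p$th. The superscript $[m]$ denotes the compression to the coordinates $p+1,\dots,p+m$.

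We recall the block tridiagonal form of $G'$. Write its nonzero part as $\left(\begin{smallmatrix}D_1&N^T\\N&G''\end{smallmatrix}\right)$ with $D_1$ of size $d$, and put $\Gamma_1=N^TN$. Choose an orthogonal $O$, depending only on $N$, with $O^TN=\binom{\Gamma_1^{1/2}}0$. Then $O^TG''O$ has the law of $G''$ and is independent of $(D_1,N)$, so the step can be repeated. After $b$ steps we have independent Gaussian matrices $D_1,\dots,D_b$, Wishart matrices $\Gamma_1,\dots,\Gamma_b$, and a GOE remainder. By their explicit densities, the pairs $(D_l,\Gamma_l)_{l\le b}$ satisfy a large deviation principle with speed $n$, whose rate function is the sum of the first $b$ terms of \eqref{I0}.

The change of basis fixes $A$ and makes $A+G'$ block tridiagonal. Level $1$ consists of the first $p+d$ coordinates, and the remainder is level $b+1$.

\begin{lemma}\label{glow}
Let $H$ be a Jacobi operator of width $d$ with $H^{[m]}=0$. There is $R_1<\infty$ such that, for all $r$ and $\eps$, the event
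$$
|S(A+G')-S(A+H)|_r\le\eps,\quad\|G'^{[m]}\|\le\eps,\quad\|G'\|\le R_1,\quad|\tr G'|\le\sqrt n
$$
has probability at least $e^{-nI_0(H)-o(n)}$.
\end{lemma}

\begin{proof}
Take $a\ge2$ such that the pairs of $H$ equal $(0,\Id)$ for $l\ge a$. Take $b-a$ large and $\zeta$ small. With probability at least $e^{-nI_0(H)-o(n)}$, the blocks $D_l,\Gamma_l^{1/2}$ of $G'$ with $l<a$ are within $\zeta$ of those of $H$. The compression of $G'$ to the levels $l\ge a$ is conjugate to an independent GOE matrix of size $n-O(1)$. With probability tending to $1$ it has norm at most $2+\zeta$, it has $\lambda_r^\pm\ge2-\zeta$, its trace is $o(\sqrt n)$, and its blocks $D_l,\Gamma_l^{1/2}$ with $l\le b$ are within $\zeta$ of $0,\Id$.

The last three requirements then hold. By Lemma \ref{glue}, for both $M=A+G'$ and $M=A+H$ and $j\le r$, $\lambda_j^\pm(M)$ is within $\zeta+O((b-a)^{-2})$ of $\max\{2,\lambda_j^\pm(M_{\le b})\}$. The two compressions $M_{\le b}$ differ in norm by at most $3\zeta$.
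\end{proof}

\begin{lemma}\label{gup}
Let $r,R,\Theta$ and $\eps\in(0,1)$ be given. For large $n$, uniformly in $\|A\|\le R$, $S$ and $t$,
$$
\bbP\big[|S(A+G')-S|_r\le t,\ \|G'^{[m]}\|\le\eps\big]\le e^{\eps n-n\min(\Theta,\iota)},
$$
where $\iota$ is the infimum of $I_0(H)$ over Jacobi operators of width $d+2r$ with $H^{[m]}=0$ and $|S(A+H)-S|_r\le t+6\eps$.
\end{lemma}

\begin{proof}
Let $M=A+G'$. Discarding probability $e^{-\Theta n}$, we add to the event the conditions $\|M\|,\|G'\|\le R_1$ and $\lambda_r^\pm(M)\ge2-\eps$, for a suitable $R_1\geq 1$. The event and the law of $G'$ are invariant under rotations that fix $E_0=\bbR^{p+d}$ pointwise.

We first make the extreme eigenvectors visible from the first level. Let $\cU$ be the span of the top $r$ and bottom $r$ eigenvectors of $M$. Choose a $2r$-dimensional space $F\perp E_0$ with $\cU\subset E_0\oplus F$, and let $E=\bbR^{p+d+2r}$. After an independent uniform rotation of $E_0^\perp$, $F$ is distributed as the range of a matrix $\binom{g_1}{g_2}$ with independent $N(0,1/n)$ entries, where $g_1$ is $2r\times2r$. Fix $\zeta\le\frac15$ with $17r\zeta^2\le\eps/2$. The event $\|g_1-4\zeta\Id\|\le\zeta$, $\|g_2\|\le2$ has probability at least $e^{-17r\zeta^2n}$, and it implies
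\begin{equation}\label{visible}
|P_Eu|\ge\zeta|u|\quad\text{for all }u\in\cU .
\end{equation}
So we may add \eqref{visible} to the event, at the price of a factor $e^{\eps n/2}$.

Now tridiagonalize with width $d+2r$, so that $E$ is level $1$. Let $\cU_j$ be spanned by the top $j\le r$ eigenvectors. The space $P_E\cU_j$ has dimension $j$. Each $v=P_Eu$ in it satisfies $|P_{\cU_j}v|\ge\langle v,u\rangle/|u|\ge\zeta|v|$. The vectors $y=(M+2R_1)^{b-1}v$ therefore form a $j$-dimensional subspace of the first $b$ levels, and the spectral component of $y$ below $\lambda_j^+(M)-\eps/2$ has length at most $\zeta^{-1}(1-\eps/(6R_1))^{b-1}|y|$. The same is true for $-M$. Hence there is $b_0\ge2$, depending only on $\zeta,\eps,R_1$, such that
\begin{equation}\label{krylov}
\lambda_j^\pm(M_{\le b})\ge\lambda_j^\pm(M)-\eps,\qquad b\ge b_0,\ j\le r.
\end{equation}

Fix $\ell$ with $3(R+3R_1)/\ell^2\le\eps$. A pair with $\|D_l\|>\eps$ or $\|\Gamma_l^{1/2}-\Id\|>\eps$ contributes at least some $c(\eps)>0$ to \eqref{I0}. So there is a constant $b_1$ with the following property. If the first $b_1$ pairs have total cost less than $\Theta$, then some interval $[a,b]\subset[b_0,b_1]$ with $b-a=\ell$ contains no such pair. In that case let $H$ have the pairs of $G'$ for $l\le b$, and $(0,\Id)$ afterwards. Then $(A+H)_{\le b}=M_{\le b}$ and $\|(A+H)_{\ge a}\|\le2+3\eps$. By \eqref{krylov} and Lemma \ref{glue},
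$$
\lambda_j^\pm(M)-\eps\le\lambda_j^\pm(A+H)\le\max\{\lambda_j^\pm(M),2+3\eps\}+\eps\le\lambda_j^\pm(M)+5\eps .
$$
Replacing $H^{[m]}$ by $0$ moves $H$ by at most $\eps$ and does not increase its cost. On our event, therefore, the first $b_1$ pairs cost at least $\min(\Theta,\iota)$. The probability that they cost at least $x$ is at most $e^{-nx+o(n)}$, and by monotonicity this is uniform in $x\in[0,\Theta]$.
\end{proof}

\begin{remark}\label{widen}
We can widen $H$ by replacing each $(D_l,\Gamma_l)$ with $(D_l\oplus0,\Gamma_l\oplus\Id)$. This does not change $I_0(H)$. It does not change $S(A+H)$ either, because it adds a direct summand of norm $2$ to an operator with essential spectrum $[-2,2]$. The cost is also unchanged if all blocks are conjugated by the same orthogonal matrix.
\end{remark}

\section{Lower bound}

\begin{proof}[Proof of \eqref{L} for Theorem \ref{above}]
Let $I(k)<\infty$. Restrict $k$ to $[0,L]^2$, with $L=1$ if $a_n=n$, and average it over an $m\times m$ grid. This does not increase $I(k)$, and approximates $k$ in $L^2$. So we may assume that $k$ is such a step kernel, with values $y_{a,b}$. Apply Lemma \ref{tilt} to the first $N=\lfloor La_n\rfloor$ indices. Its event has probability at least $\exp[-a_n^2I(k)-o(a_n^2)]$, and $S(\bar X/a_n)\to S(k)$. The remaining entries, if any, form an independent centered matrix, whose norm is $O(\sqrt n)=o(a_n)$ with probability tending to $1$.
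\end{proof}

\begin{proof}[Proof of \eqref{L} for Theorem \ref{main}]
Let $I(\omega)<\infty$. Since $h_p$ is convex and $h_p(\Id)=0$, we may move $\Gamma$ slightly towards $\Id$ and assume it invertible. Put $A=A(Z,\Gamma)$ and $S=S(\omega)$. Take $\rho\le\eps<1$ from Theorem \ref{compare}, with $R=\|A\|+1$ and $\Theta=I_0(H)+1$.

Let $T_0=\{1,\dots,p\}$. Let $T_1$ consist of $m$ further groups of $\ell=\lfloor\tau\sqrt n\rfloor$ indices each, and $T=T_0\cup T_1$. Write $N=W_{T^cT_0}$. For small $\zeta$ and large $L$, let $\cA$ be the intersection of the following independent events for the frozen entries.
\begin{enumerate}
\item[(i)] $X_{T_1T_1}$ is as in Lemma \ref{tilt}, with $y_{a,b}=z_{p+a,p+b}/\tau$.
\item[(ii)] For $i\in T_0$, $|W_{i,j}-z_{i,j}|\le\zeta$ if $j\in T_0$, and $|\sqrt\ell\,W_{i,j}-z_{i,p+a}|\le\zeta$ if $j$ is in group $a$.
\item[(iii)] $\|N^TN-\Gamma\|\le\zeta$, and the rows of $N$ have length at most $L/\sqrt n$.
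\end{enumerate}
Lemma \ref{tilt} and \eqref{tails} bound the probabilities of (i) and (ii) from below, with the first two terms of $I(\omega)$ as rates. For (iii), Cram\'er's theorem gives $n_1$ such that an average of $n_1$ independent matrices $\xi\xi^T$ is within $\zeta/2$ of $\Gamma$ with probability greater than $e^{-n_1(h_p(\Gamma)+\eps/2)}$. For large $L$ this remains true with the restrictions $|\xi|\le L$. We impose this event on consecutive sets of $n_1$ rows. Altogether
$$
\bbP(\cA)\ge\exp[-n(I(\omega)-I_0(H)+\eps)].
$$

Fix frozen entries in $\cA$, and let $Y=W-W^\circ$. Take an orthonormal basis that begins with $e_1,\dots,e_p$, the normalized indicators of the $m$ groups, and the columns of $N(N^TN)^{-1/2}$. Let $E$ be the span of these vectors, and $V$ the span of the indicators. Let $\tilde A$ be the operator with matrix $A$ in this basis. If $\zeta$ is small, $\|Y-\tilde A\|\le\rho/2$.

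Put $\pi_i=\ell^{-1/2}$ on $T_1$ and $\pi_i=n^{-1/2}$ off $T$. Then $\sum\pi_i^2\le m+1$ and $|P_Ee_i|\le C\pi_i$. Take $w_i=K\pi_i$ off $T_0$, with $K$ a large constant. If $w(B)\le1$, then $\|\tilde AP_B\|\le C\|A\|/K$, which gives (A2). Over the pairs that are not frozen, $\alpha_{i,j}\le K^2\ell^{-1/2}$ and $\sum\alpha_{i,j}^2=O(n)$. So the background is $(\rho,R)$-admissible.

Let $\cB$ be the event of Lemma \ref{glow} in this basis. Both $\cB$ and the law of $G'$ are invariant under $G'\mapsto G'_O=OG'O^T$, where $O$ is a uniform rotation of $E^\perp$. Fix $G'\in\cB$ and use only the randomness of $O$. For a unit vector $u$ and $i\notin T_0$,
$$
\bbE(Ou)_i^4\le8|P_Ee_i|^4+Cn^{-2}\le C\pi_i^4 .
$$
So if $U$ consists of the $2r$ extreme eigenvectors of $\tilde A+G'$,
$$
\bbE\sum_i|(OU)_i|^2\,{\bf 1}_{|(OU)_i|>w_i}\le C/K^2 .
$$
By \eqref{trunc}, for large $K$ we have $\Delta_\infty(\tilde A+G'_O)\le2\eps$ with probability at least $\frac34$.

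A unit vector $x\in\bbR^{T_1}$ is $x_1+x_2$ with $x_1\in V$ and $x_2\in E^\perp$. The mean of $\langle x,G'_Ox\rangle$ is
$$
\langle x_1,G'x_1\rangle+|x_2|^2\,\tr(P_{E^\perp}G')/\dim E^\perp,
$$
which is at most $\eps+o(1)$ in absolute value. By concentration of Lipschitz functions on the sphere, $|\langle x,G'_Ox\rangle|\le2\eps$ outside an event of probability $e^{-cn}$. A $\frac14$-net of such $x$ has $e^{O(\sqrt n)}$ points, so $\|(G'_O)_{T_1T_1}\|\le4\eps$ with probability tending to $1$.

Since $G^\circ=G'-G'_{T_1T_1}$, we have shown that
$$
\bbP[\Delta_\infty(Y+G^\circ)\le7\eps]\ge\tfrac12\bbP(\cB)\ge e^{-nI_0(H)-o(n)},
$$
uniformly on $\cA$. By Theorem \ref{compare}, given the frozen entries, $|S(W)-S|_r\le10\eps$ with probability at least $e^{-n(I_0(H)+2\eps)}$. We multiply by $\bbP(\cA)$. As $\eps$ is arbitrary, \eqref{L} follows.
\end{proof}

\section{Upper bound}

\begin{proof}[Proof of \eqref{U} for Theorem \ref{above}]
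Fix $S,r,\eps,\Theta$. Since $n=o(a_n^2)$, Lemma \ref{norm} gives $R$ such that, for every fixed $\nu$, $\|X/a_n\|_{(\nu)}\le R$ outside an event of probability $e^{-\Theta a_n^2}$. (When $a_n=n$ the mean contributes a bounded matrix of rank one.) With $\nu\ge R^2/\eps^2$, the matrix $X/a_n$ is then within $\eps$ of a symmetric matrix of rank at most $\nu$ and norm at most $R$. By \eqref{net} it lies in one of $e^{O(n)}$ fixed closed balls of radius $2\eps$.

Consider a ball of positive probability that meets $\{|S(\cdot)-S|_r\le\eps\}$. By Lemma \ref{convex} its probability is at most $\exp[-\frac12\sum_{i,j}h(\bar x_{i,j})]$, where $\bar X/a_n$ is in the ball. Let $k$ take the values $\bar x_{i,j}$ on the squares of side $1/a_n$, and $0$ elsewhere. Then $S(k)=S(\bar X/a_n)$, so $|S(k)-S|_r\le5\eps$, and the bound is $\exp[-a_n^2I(k)]$. We sum over the balls and let $\Theta,r\to\infty$ and $\eps\to0$.
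\end{proof}

\begin{proof}[Proof of \eqref{U} for Theorem \ref{main}]
Fix $S,r,\Theta$ and $\eps\in(0,\frac12)$, and put $\iota=\inf\{I(\omega):|S(\omega)-S|_r\le20\eps\}$. It is enough to prove
\begin{equation}\label{goal}
\limsup_{n\to\infty}\frac1n\log\bbP[|S(W)-S|_r\le\eps]\le4\eps-\min\{\Theta,(1-\eps)\iota\}.
\end{equation}

By Lemma \ref{norm} and a union bound over $2^n$ sets, there is $R\ge1$ such that for any fixed $\nu_*$, outside an event of probability $e^{-\Theta n}$,
\begin{equation}\label{good}
\|W\|\le R,\qquad\|W_{BB}\|_{(\nu_*)}\le R\quad\text{for all }|B|\le n/\nu_* .
\end{equation}
Let $\rho_0$ be given by Theorem \ref{compare} for $r,2R,\Theta,\eps$. Put
$$
\rho=\min\{\rho_0/3,\ \eps/(2R)\},\qquad\nu_*=\lceil(R^2+2r)/\rho^2\rceil+1 .
$$
We choose $0<\delta_1<\dots<\delta_{\nu_*}=1/\nu_*$ from the top down. Each $\delta_\nu\le\delta_{\nu+1}/8$ is taken small in terms of $\delta_{\nu+1}$ and the constants already fixed. The requirements will appear below.

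\smallskip
\emph{Step 1: the background.} Suppose that \eqref{good} holds and $|S(W)-S|_r\le\eps$. Let $U$ consist of the top $r$ and bottom $r$ eigenvectors of $W$. Define
$$
\Phi_\nu=\max_Z\,[2\tr WZ-\|Z\|_{HS}^2],\qquad\Psi_\nu=\max_{|B|\le\delta_\nu n}\|P_BU\|_{HS}^2,
$$
where $Z$ is symmetric, of rank at most $\nu$, and supported on at most $\delta_\nu n$ indices. Both increase with $\nu$, and $0\le\Phi_\nu\le R^2$, $0\le\Psi_\nu\le2r$. So for some $\nu<\nu_*$ both increase by at most $\rho^2$ from $\nu$ to $\nu+1$.

Let $Z$ attain $\Phi_\nu$. By scaling, $\|Z\|_{HS}^2=\Phi_\nu\le R^2$. If $|v|=1$ and $a=\langle v,(W-Z)v\rangle$, adding $avv^T$ to $Z$ increases the functional by $a^2$. Therefore
\begin{equation}\label{reg}
\|(W-Z)_{BB}\|\le\rho\quad\text{whenever }|B|\le\delta_{\nu+1}n/2 .
\end{equation}

Let $T$ consist of the support of $Z$ and the indices of the $\lfloor\delta_\nu n\rfloor$ longest rows of $U$, so that $|T|\le2\delta_\nu n$. Put $K=4r/\delta_{\nu+1}$ and
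$$
w_i^2=\frac{K+m_i}n,\qquad m_i=\big\lceil n(|U_i|^2+\rho^{-2}|Ze_i|^2)\big\rceil\,{\bf 1}_{i\in T}.
$$
Then $\sum m_i\le C_1n$ and $\sum w_i^2\le C_2$, where $C_1=2r+R^2/\rho^2+1$ and $C_2=K+C_1$. Let $\eta=\rho/(\sqrt KC_2^2)$ and $T_0=\{i:w_i>\eta\}$. For large $n$, $T_0\subset T$. The bound $p=|T_0|\le C_2/\eta^2$ does not involve $\delta_\nu$. We reset $w_i=\infty$ on $T_0$, and put $T_1=T\setminus T_0$ and $Y=W-W^\circ$.

This background is $(\rho_0,2R)$-admissible. Condition (A1) holds if $2\delta_\nu\le\rho$. A pair that is not frozen has one index outside $T$ and the other outside $T_0$. Over such pairs $\alpha_{i,j}\le\rho/C_2^2$ and $\sum\alpha_{i,j}^2\le nC_2^2$, which gives (A3). If $w(B)\le1$, then $B\cap T_0=\emptyset$ and $|B|\le n/K$, so $|B\cup T|\le\delta_{\nu+1}n/2$. Moreover
$$
YP_B=ZP_B+P_T(W-Z)P_{B\cap T}+P_{T_0}(W-Z)P_{B\setminus T}.
$$
The first term has norm at most $\rho$ by the choice of $w$, and so do the other two by \eqref{reg}. This is (A2).

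The set $B=\{i:|U_i|>w_i\}$ is disjoint from $T$ and has at most $2rn/K=\delta_{\nu+1}n/2$ elements. Hence $\|P_BU\|_{HS}^2\le\Psi_{\nu+1}-\Psi_\nu\le\rho^2$, and \eqref{trunc} gives $\Delta_\infty(W)\le2\eps$.

\smallskip
\emph{Step 2: the union bound.} Let $N=W_{T^cT_0}$, $n'=n-|T|$ and $\Gamma(W)=\frac n{n'}N^TN$. By \eqref{reg}, $W_{TT}$ is within $2\eps$ of a point $Z_0$ of the net \eqref{net} for matrices on $T$ of rank at most $\nu$. Since $\|\Gamma(W)\|\le2R^2$, the matrix $\Gamma(W)$ lies in a member $\mathcal O$ of a fixed finite family of closed balls of radius $\eps^2$.

Call $(\nu,T,(m_i),Z_0,\mathcal O)$ the \emph{data}. They determine $w$ and $T_0$. Given $\nu$ and $T$, there are at most $\binom{\lfloor C_1n\rfloor+|T|}{|T|}$ choices of $(m_i)$ and $(CR/\eps)^{2\nu_*|T|}$ choices of $Z_0$. So if the $\delta_\nu$ are small there are at most $e^{\eps n}$ possible data.

From now on the data are fixed and deterministic. We must bound the probability that the background is admissible, that $\Delta_\infty(W)\le2\eps$, and that the events
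$$
\cA_1=\{\|W_{TT}-Z_0\|\le2\eps\},\qquad\cA_2=\{\Gamma(W)\in\mathcal O\}
$$
occur. These two events are independent and involve only frozen entries, and $\Gamma(W)$ is an average of $n'$ independent matrices $\xi\xi^T$. We may assume $\bbP(\cA_1)\ge e^{-\Theta n}$ and $\bbP(\cA_2)>0$. By Lemma \ref{convex} there are $\bar Z$ with $\|\bar Z-Z_0\|\le2\eps$, and a positive semidefinite $\bar\Gamma\in\mathcal O$, such that
\begin{equation}\label{frozen}
\bbP(\cA_1)\le\exp\Big[-\sum_{i\le j}h(\sqrt n\,\bar z_{i,j})\Big],\qquad\bbP(\cA_2)\le\exp[-(1-\eps)nh_p(\bar\Gamma)].
\end{equation}

\smallskip
\emph{Step 3: the entries that are not frozen.} Condition on an admissible $Y$ in $\cA_1\cap\cA_2$. Let $V$ be the projection of the range of $Z_0$ on $\bbR^{T_1}$, and $m=\dim V\le\nu_*$. Then $Z_0$ acts on $\bbR^{T_0}\oplus V$. Write $N=O(N^TN)^{1/2}$, where $O$ has orthonormal columns in $\bbR^{T^c}$. For small $\delta_\nu$,
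$$
\|(N^TN)^{1/2}-\bar\Gamma^{1/2}\|\le\|N^TN-\bar\Gamma\|^{1/2}\le2\eps .
$$
Take an orthonormal basis that begins with the $e_i$, $i\in T_0$, a fixed basis of $V$, and the columns of $O$. In it $Y$ is within $4\eps$ of $A=A(Z_0,\bar\Gamma)$. This matrix depends only on the data, and its size and norm are bounded.

The matrix $G'=G^\circ+G_{T_1T_1}$ is a GOE matrix on the complement of $T_0$. Its second term is independent of the first and, for small $\delta_\nu$, has norm at most $\eps$ with probability at least $\frac12$. By Theorem \ref{compare} and Lemma \ref{gup}, with $d=m+p+1$,
\begin{align}
\bbP[\Delta_\infty(W)\le2\eps\mid Y]
&\le e^{\eps n}\,\bbP[|S(Y+G^\circ)-S|_r\le5\eps]+e^{-\Theta n}\notag\\
&\le2e^{\eps n}\,\bbP[|S(A+G')-S|_r\le10\eps,\ \|G'^{[m]}\|\le\eps]+e^{-\Theta n}\notag\\
&\le3e^{2\eps n-n\min(\Theta,\iota')}.\label{unfrozen}
\end{align}
Here $\iota'$ is the infimum of $I_0(H)$ over $H$ of width $d+2r$ with $H^{[m]}=0$ and $|S(A+H)-S|_r\le16\eps$. We may assume $\iota'<\Theta$, and we pick such an $H$ with $I_0(H)\le\iota'+\eps$.

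\smallskip
\emph{Step 4: the configuration.} If $0<c<c_+$, then $C=\int e^{c\max(x,0)^2}d\mu<\infty$. Hence $\Lambda(\theta)\le\log C+\theta^2/(4c)$ for $\theta\ge0$, and $h(x)\ge cx^2-\log C$ for $x\ge0$. The same holds on the negative half line. So there is $L$, depending only on $\mu,\eps,\Theta$, such that for $|x|>L$
$$
h(x)\ge(1-\eps)q(x)\ \text{ if }q(x)<\infty,\qquad h(x)\ge\Theta x^2/\eps^2\ \text{ if }q(x)=\infty .
$$
In the rows and columns $T_0$ of $\bar Z$, replace by $0$ the entries with $\sqrt n|\bar z_{i,j}|\le L$ or $q(\bar z_{i,j})=\infty$. Call the result $Z'$. The sum in \eqref{frozen} is at most $\Theta n$, so for small $\delta_\nu$
$$
\|Z'-\bar Z\|_{HS}^2\le4p\delta_\nu L^2+2\eps^2\le4\eps^2 .
$$
Thus $\|Z'-Z_0\|\le4\eps$.

Using Remark \ref{widen}, widen $H$ by the orthogonal complement of $V$ in $\bbR^{T_1}$, and pass to the standard basis of $\bbR^{T_1}$ in every block. The resulting $H'$ has the same cost, and its corner corresponding to $T_1$ is zero. So $\omega=(p,|T_1|,n^{-1/2},Z',\bar\Gamma,H')$ is a configuration with $|S(\omega)-S|_r\le20\eps$. The product of the bounds in \eqref{frozen} and \eqref{unfrozen} is at most
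$$
3\exp[3\eps n-(1-\eps)nI(\omega)]\le3\exp[3\eps n-(1-\eps)n\iota].
$$
Each of the data that we set aside contributes at most $3e^{2\eps n-\Theta n}$. Summing over the data proves \eqref{goal}, and with it Theorem \ref{main}.
\end{proof}

\begin{remark}
In \cite{CDG} the diagonal is multiplied by $\sqrt2$. Theorem \ref{main} holds for that model with $q(z_{i,i}/\sqrt2)$ in place of $q(z_{i,i})$. Indeed Lemma \ref{tilt} and Section 3 do not depend on the variance of the diagonal. In Step 1 above, $|W_{i,i}|\le\rho w_i+\rho\le\eps$ for $i\in T_1$. This convex condition can be added to $\cA_1$, and these entries can then be deleted from $\bar Z$.
\end{remark}

\section{Tails}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Let $R,\eps>0$. If \eqref{subg} fails, there are $t>R$ and a sign such that $\mu\{\pm x\ge t\}\ge e^{-\eps t^2}$. If all entries of a principal submatrix of size $N=\lceil Ra_n/t\rceil\le n$ satisfy $\pm x_{i,j}\ge t$, then $\|X\|\ge Ra_n$. This has probability at least $e^{-\eps t^2N^2}$. As $\eps$ is arbitrary, $a_n^{-2}\log\bbP[\|X\|\ge Ra_n]\to0$ for every $R$. This is incompatible with compact level sets.
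\end{proof}

For (b) we construct a law for which a large eigenvalue is best produced by a hub. A large diagonal entry always helps the hub, but it will be available only for some $n$.

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Let $y_1=10$ and $y_{i+1}=y_i^{10}$. Let $\mu_1$ be the standard Gaussian law conditioned on $|x|\notin\bigcup_i[y_i,y_i^3]$. Its variance is at most $1$. For a small $\delta>0$ put
$$
\mu=\tfrac12\mu_1+(\tfrac12-\delta)\mu_2+\delta\mu_3,
$$
where $\mu_2$ is the point mass at $0$, $\mu_3$ is uniform on $\{-b,b\}$, and $b$ is chosen to make the variance $1$. Then $\frac12\le\delta b^2\le1$. We define costs with $q(x)=x^2/2$. Write $\lambda(\omega)$ for the entry $s_1^+$ of $S(\omega)$, and call $\omega$ \emph{loopless} if $z_{i,i}=0$ for all $i\le p$. Let
$$
\alpha=\lim_{\eps\to0}\ \inf\{I(\omega):\omega\text{ loopless},\ \lambda(\omega)\ge6-\eps\}.
$$

The lower bound used \eqref{tails} only in (ii), for $t$ of order $n^{1/4}$ and $n^{1/2}$. So \eqref{L} holds along $n=y_i^{16}$. The upper bound used only that $\int e^{cx^2}d\mu<\infty$ for $c<\frac12$, and so remains valid. Along $n=y_i^4$ the event $\max_j|W_{j,j}|\le\eps$ fails with probability at most $Cne^{-n^{3/2}/2}$. We can then add this convex condition to $\cA_1$ and delete the diagonal entries of the hubs from $Z'$, so that \eqref{U} holds with loopless configurations only. By exponential tightness,
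\begin{equation}\label{badn}
\liminf_{n\to\infty}\frac1n\log\bbP[\lambda_1^+(W)\ge6]\le-\alpha .
\end{equation}
We will find a configuration with $\lambda>6$ and cost less than $\alpha$. Then for some $x>6$ we have $\limsup\frac1n\log\bbP[\lambda_1^+(W)\ge x]>-\alpha$. In view of \eqref{badn}, no rate function can give both the upper bound on $[x,\infty)$ and the lower bound on $(6,\infty)$.

Below, $C$ denotes absolute constants. Replacing $\delta$ by $100\delta$ in $\mu$, with the same $b$, gives a law with second moment $\Gamma\ge50$ and relative entropy at most $C\delta$. So $h_1(\Gamma)\le C\delta$. A single hub with this $\Gamma$ has $\lambda\ge\sqrt{50}$, and therefore $\alpha\le C\delta$.

With $\gamma=\delta\log(1/\delta)$ we have $\int e^{\gamma x^2}d\mu\le3$. Hence $\Lambda(\theta)\le C\theta^2/\gamma$ and $h(x)\ge\gamma x^2/C$. Also $\bbE\exp[2\beta_0\langle v,\xi\rangle^2]\le2$ for all $p$ and $|v|\le1$, with $\beta_0=\gamma/C$. From $e^y\le1+y+y^2e^y$ for $y\ge0$ and the Cauchy-Schwarz inequality,
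\begin{equation}\label{hub}
h_p(\Gamma)\ge\beta(\langle v,\Gamma v\rangle-2)\quad\text{if }0<\beta\le\beta_0\text{ and }2\beta^2\,\bbE\langle v,\xi\rangle^8\le1 .
\end{equation}
Some $\beta_1=\beta_1(\delta)>0$ is allowed in \eqref{hub} for all $p$ and $|v|\le1$. Expanding the eighth moment in cumulants, we find $\eta=\eta(\delta)>0$ such that it is at most $106$ when $\max|v_i|\le\eta$. For such $v$, and small $\delta$, the value $\beta_0$ is allowed.

For small $\eps\le\delta$ take a loopless $\omega$ with $I(\omega)\le\alpha+\eps$ and $\lambda(\omega)\ge6-\eps$. Since $I(\omega)\le C\delta$, we have $\|Z\|^2\le C/\log(1/\delta)$, and the blocks of $H$ are within $C\sqrt\delta$ of $0$ and $\Id$. By \eqref{hub}, $\|\Gamma\|$ is bounded in terms of $\delta$. The value $\lambda(\omega)$ lies above the essential spectrum, so it has a unit eigenvector $u$. Let $v$ be the first $p$ coordinates of $u$. From
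$$
\lambda(\omega)\le\|Z\|+\|H\|+2\langle v,\Gamma v\rangle^{1/2}
$$
we get $\langle v,\Gamma v\rangle\ge3$ if $\delta$ is small. By \eqref{hub}, $I(\omega)\ge\beta_1$, and so $\alpha>0$. If $\max|v_i|\le\eta$, we would get $\gamma/C\le I(\omega)\le C\delta$, which is false for small $\delta$. We fix such a $\delta$. Then some hub $i$ has $|v_i|>\eta$.

For small $t>0$ multiply $Z$ and the $D_l$ by $1-t$, and replace $\Gamma$ and the $\Gamma_l$ by $(1-t)\Gamma+t\,\Id$ and $(1-t)\Gamma_l+t\,\Id$. To change $\Gamma$ we widen $H$ by $p$ new coordinates, and couple the hubs to the old and the new ones through $(\sqrt{1-t}\,\Gamma^{1/2},\sqrt t\,\Id)$. A rotation of these $2p$ coordinates in every block restores the form of a configuration (Remark \ref{widen}). By convexity the new cost is at most $(1-t)I(\omega)$. The quadratic form at $u$ decreases by at most $C_1t$, where $C_1$ depends only on $\delta$.

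Now set $z_{i,i}=2C_1t/\eta^2$. This raises the quadratic form by at least $2C_1t$, and the cost by $2C_1^2t^2/\eta^4$. Choose $t$, independently of $\eps$, so that the last quantity is at most $\alpha t/2$. The new configuration has $\lambda\ge6-\eps+C_1t$ and cost at most $\alpha+\eps-\alpha t/2$. For small $\eps$ it is the one we need.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} F. Augeri, Nonlinear large deviation bounds with applications to Wigner matrices and sparse Erd\H{o}s-R\'enyi graphs, \emph{Ann. Probab.} 48 (2020).

\bibitem{AGH} F. Augeri, A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of sub-Gaussian matrices, \emph{Comm. Math. Phys.} 383 (2021).

\bibitem{Ch} S. Chatterjee, A generalization of the Lindeberg principle, \emph{Ann. Probab.} 34 (2006); and A simple invariance theorem, preprint (2005).

\bibitem{CV} S. Chatterjee and S. R. S. Varadhan, Large deviations for random matrices, \emph{Commun. Stoch. Anal.} 6 (2012).

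\bibitem{CD} N. A. Cook and A. Dembo, Large deviations of subgraph counts for sparse Erd\H{o}s-R\'enyi graphs, \emph{Adv. Math.} 373 (2020).

\bibitem{CDG} N. A. Cook, R. Ducatez and A. Guionnet, Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices, arXiv:2302.14823.

\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, second edition, Springer, 1998.

\bibitem{FK} A. Frieze and R. Kannan, Quick approximation to matrices and applications, \emph{Combinatorica} 19 (1999).

\bibitem{GNR} F. Gamboa, J. Nagel and A. Rouault, Sum rules via large deviations, arXiv:1407.1384; and Sum rules and large deviations for spectral matrix measures, arXiv:1601.08135.

\bibitem{GH1} A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices, \emph{Ann. Probab.} 48 (2020).

\bibitem{GH2} A. Guionnet and J. Husson, Asymptotics of $k$ dimensional spherical integrals and applications, arXiv:2101.01983.

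\bibitem{GZ} A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, \emph{Electron. Commun. Probab.} 5 (2000).

\bibitem{Han} Y. Han, Large deviations of the spectral radius of iid subgaussian random matrices, arXiv:2610.05498.

\bibitem{HK} J. Husson and J. Ko, Spherical integrals of sublinear rank, arXiv:2208.03642.

\bibitem{KS} R. Killip and B. Simon, Sum rules for Jacobi matrices and their applications to spectral theory, \emph{Ann. of Math.} 158 (2003).

\bibitem{NRS} J. Neeman, C. Radin and L. Sadun, Moderate deviations in cycle count, \emph{Random Structures Algorithms} (2023), doi:10.1002/rsa.21147.

\bibitem{RV} M. Rudelson and R. Vershynin, Hanson-Wright inequality and sub-gaussian concentration, \emph{Electron. Commun. Probab.} 18 (2013).

\end{thebibliography}

\end{document}
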